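# Theta towers and the unitary form of the non-tempered Gan–Gross–Prasad problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an exact direct integral decomposition for the Bessel and Fourier–Jacobi restrictions of a large class of non-tempered unitary representations of classical groups. It holds in every rank and corank, over every local field of characteristic zero. The class contains all representations of Arthur type of complex orthogonal and symplectic groups, and all special unipotent representations of real orthogonal, symplectic and metaplectic groups. It also contains all unramified representations of Arthur type in odd residue characteristic.

The proof rests on one identity between unitary representations: moving a Bessel or Fourier–Jacobi functor past a theta lift shortens the Arthur block by one and raises the corank by one. Iterating it turns a non-tempered problem into a tempered problem of higher corank.

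## 1. Introduction

### Motivation and purpose of the paper

The restriction of a unitary representation $\pi$ of a classical group can be studied in two ways. One may ask for the irreducible quotients of its smooth vectors, as in the Gan–Gross–Prasad (GGP) conjectures [GGP12, GGP20]. One may also ask for the direct integral decomposition of its Hilbert space. For non-tempered $\pi$, the second question goes back to the work of Clozel [Cl] and Venkatesh [Ve] on restrictions of automorphic forms.

For general linear groups the answer is known. Every block $\rho\boxtimes S_b$ of the Arthur parameter becomes $\rho\boxtimes S_{b-1}$, and a tempered parameter fills the remaining dimensions. Here $S_b$ is the irreducible representation of $\mathrm{SL}_2(\mathbb C)$ of dimension $b$. For the other classical groups one must also say which members of the packets occur.

Haan and Kwon [HK] prove three families of the global non-tempered conjecture by passing a period through a single theta lift. We show that locally this passage is an isomorphism of Hilbert spaces, and that it remains valid when the input is reducible and non-tempered. It can therefore be repeated along a tower of any length.

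### Bessel and Fourier–Jacobi functors

Let $F$ be a local field of characteristic zero, and let $E$ be $F$ or a quadratic field extension. A *space* is a non-degenerate Hermitian or skew-Hermitian space over $E$. Let $G(V)$ be the isometry group of $V$, or its metaplectic double cover when $V$ is symplectic.

Fix a one-dimensional space $L$ and an integer $c\ge -1$. We require $L$ to have the sign of $V$ when $c$ is odd, and the opposite sign when $c$ is even. With $\mathbb H$ the hyperbolic plane, put
$$V_{2r}=V\oplus \mathbb H^r,\qquad V_{2r+1}=V\oplus L\oplus\mathbb H^r\qquad(r\ge0).$$
If $-L$ embeds in $V$, define $V_{-1}$ by $V=V_{-1}\oplus(-L)$. A unitary representation $\tau$ of $G(V)$ gives a unitary representation $I_c(\tau)$ of $G(V_c)$ as follows.

| $c$ | $I_c(\tau)$ |
|---|---|
| $-1$ | the restriction of $\tau$ |
| $0$ | the tensor product of $\tau$ with the Weil representation $\omega_{V,L}$ |
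| odd, $c\ge1$ | $L^2$-induction from the Bessel subgroup of corank $c$ |
| even, $c\ge2$ | $L^2$-induction from the Fourier–Jacobi subgroup of corank $c$ |

The *unitary GGP problem* is to decompose $I_c(\tau)$.

### Earlier results

For tempered $\tau$, the Plancherel formula reduces the problem to the tempered GGP conjecture; see [SV, §6], [Wa], [BP]. The smooth non-tempered problem is treated by Chan [Ch] for general linear groups and by Chen–Chong–Wang [CCW] for $L$-packets of Arthur type.

The exact non-tempered decompositions known to us for classical groups concern special families. They include minimal representations [KØ], groups of real rank one [MO, We], and spaces reached by one theta lift [GG, Sa]. We know of no earlier law that allows an unbounded number of non-tempered blocks of arbitrary sizes.

### Main theorem

Set $m(V)=\dim V-2$, $\dim V-1$ or $\dim V$ according as $V$ is orthogonal, unitary or symplectic. For spaces $W,V$ of opposite signs, put
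$$d(W,V)=\dim V-m(W)-1 .$$
By Adams' recipe, the theta lift from $G(W)$ to $G(V)$ adds a block of size $d(W,V)$ to the Arthur parameter. We write $\Theta_V$ for the unitary theta lift, defined by integrating matrix coefficients (§3). A representation is called *$k$-tempered* if, roughly, its exponents are at most $k/2$ (§2.4).

**Theorem 1.1.** *Let $d=d(W,V)\ge1$, and let $\tau$ be a $(d-1)$-tempered unitary representation of $G(W)$, not necessarily irreducible. For every $c\ge-1$ and $L$ for which $V_c$ is defined,*
$$I_c\big(\Theta_V(\tau)\big)\;\cong\;\Theta_{V_c}\big(I_{c+1}(\tau)\big).$$
*The lift on the right has $d(W_{c+1},V_c)=d-1$.*

The branching law needs three more pieces of notation.

- A *standard character* is a unitary character built from the determinant and, for orthogonal groups, the spinor norm. It is defined compatibly on all groups of a given type.
- An irreducible unitary representation $u$ of $\mathrm{GL}_n(E)$ has a depth $j$ and an adduced representation $u^-$ of $\mathrm{GL}_{n-j}(E)$ (§5). We write $u^\flat$ for $u^-$ when $c$ is odd, and for a fixed twist of $u^-$ when $c$ is even.
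- For $\pi_0$ irreducible and tempered, $\Sigma_c(\pi_0)$ is the set of its tempered GGP partners in corank $c$, defined by non-vanishing of the local period (§5.2).

**Theorem 1.2.** *Let $V^0,\dots,V^k$ be spaces of alternating signs such that the numbers $d_i=d(V^{i-1},V^i)$ satisfy $1\le d_1\le\dots\le d_k$. Let $\pi_0$ be an irreducible tempered representation of $G(V^0)$, let $\chi_i$ be standard characters, and let $u$ be an irreducible unitary representation of $\mathrm{GL}_n(E)$, $n\ge0$, of depth $j$. Define*
$$\pi_i=\Theta_{V^i}(\pi_{i-1})\otimes\chi_i,\qquad \pi=u\rtimes\pi_k. \tag{1.1}$$
*Suppose $I_c(\pi)$ is defined, and put $c_i=c+2j+k-i$. For an irreducible tempered representation $\sigma=\sigma_0$ of $G(V^0_{c_0})$, define*
$$\sigma_i=\Theta_{V^i_{c_i}}(\sigma_{i-1})\otimes\chi_i .$$
*Then, with $d\sigma$ the Plancherel measure,*
$$I_c(\pi)\;\cong\;\int^\oplus_{\Sigma_{c_0}(\pi_0)} u^\flat\rtimes\sigma_k\;d\sigma. \tag{1.2}$$
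*Each $\sigma_k$ is zero or irreducible, and distinct $\sigma$ give inequivalent non-zero $\sigma_k$.*

Leaving aside $u$ and twists by characters, Adams' recipe attaches to $\pi_k$ and $\sigma_k$ the parameters
$$\phi_{\pi_0}\oplus\bigoplus_i\eta_i\boxtimes S_{d_i}\qquad\text{and}\qquad \phi_{\sigma}\oplus\bigoplus_i\eta_i\boxtimes S_{d_i-1},$$
where the $\eta_i$ are characters. These form a relevant pair in the sense of [GGP20]. Formula (1.2) identifies the individual representations that occur, and the measure.

**Corollary 1.3.** *Formula (1.2) applies to each of the following representations.*

1. *Every representation of Arthur type of $\mathrm O(n,\mathbb C)$ or $\mathrm{Sp}(2n,\mathbb C)$.*
2. *Every special unipotent representation of $\mathrm O(p,q)$, $\mathrm{Sp}(2n,\mathbb R)$ or $\mathrm{Mp}(2n,\mathbb R)$.*
3. *Every spherical representation attached to an unramified Arthur parameter of an unramified orthogonal, symplectic or unitary group over a $p$-adic field, $p$ odd.*

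*In these cases the integral runs over the generic tempered representations of a quasi-split group.*

Our results are local, and they do not prove the global conjecture. Nor do they reach all Arthur packets of real and $p$-adic groups: a non-tempered block $\rho\boxtimes S_b$ with $\dim\rho>1$ is allowed only when it comes from $u$.

### Strategy of proof

**Step 1: Growth.** We show that $k$-temperedness is preserved by the functors $I_c$ and by the theta lifts in the tower. The unitary theta lift is due to Li [Li], and the positivity argument to Harris–Li–Sun [HLS]. Estimates for iterated lifts similar to ours appear in [He] and [BMSZ2].

**Step 2: One step of the tower.** We prove Theorem 1.1 by induction on the corank, removing one hyperbolic plane from each space at a time. The underlying orbit computation is the one used for twisted Jacquet modules by Gomez–Zhu [GZ] and for global periods in [HK, §§4, 6]. Its $L^2$ form for special inputs appears in [GG].

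**Step 3: The two ends.** Mackey theory handles $u$, using the geometry of [GGP12, §§15–16]. The Plancherel formula handles $\pi_0$.

Section 2 fixes notation. Sections 3 and 4 prove Theorem 1.1, and Section 5 carries out Step 3. Section 6 deduces Theorem 1.2 and Corollary 1.3.

## 2. Notation and preliminaries

### 2.1. Basic notation

All Hilbert spaces are separable, and all induction is unitary induction. We write $|\cdot|$ for the normalized absolute value of $E$. Note that $d(V,W)=-d(W,V)$.

Let $G=G(V)$, let $K$ be a good maximal compact subgroup, and let $\Xi=\Xi_V$ be the Harish-Chandra function. Let $A^+$ be the set of elements of a maximal split torus with $|a_1|\ge\dots\ge|a_r|\ge1$. Then $G=CA^+C$ for a compact set $C$. On $A^+$ we have, for some $N$,
$$\delta^{1/2}(a)=\prod_i|a_i|^{m(V)/2-i+1},\qquad \delta^{-1/2}(a)\ll\Xi(a)\ll\delta^{-1/2}(a)(1+\log|a_1|)^N. \tag{2.1}$$
In these coordinates Haar measure is bounded by a multiple of $\delta(a)\,da$.

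Let $\Phi(g)^{-2}$ be the operator norm of $g$ on the exterior algebra $\bigwedge_E V$, for a $K$-invariant norm that scales by $|\cdot|$. The function $\Phi^{-1}=\Phi_V^{-1}$ is submultiplicative and bi-$K$-invariant, and $\Phi(g^{-1})\asymp\Phi(g)$. By (2.1),
$$\Phi(a)\asymp\prod_i|a_i|^{-1/2},\qquad \Phi^{m(V)}\ll\Xi,\qquad \int_G\Xi^2\Phi^\varepsilon<\infty\quad(\varepsilon>0). \tag{2.2}$$
Also by (2.1), on $G(V)$ we have
$$\Xi_{V\oplus L}\ll\Xi_V\Phi_V^{1/2}. \tag{2.3}$$

Let $U$ be the unipotent radical of the stabilizer of an isotropic flag, and let $G(V')$ be the classical factor of its Levi subgroup. For $n\in U$, $h\in G(V')$ and $\varepsilon>0$,
$$\Phi_V(nh)\ll\Phi_{V'}(h),\qquad \int_U\Xi_V(nh)\Phi_V(nh)^\varepsilon\,dn\ll\Xi_{V'}(h). \tag{2.4}$$
The first bound holds because every minor of $h$ is a minor of $nh$. The second follows from Harish-Chandra's estimate for constant terms of Schwartz functions.

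### 2.2. The Weil representation

Fix a non-trivial additive character of $F$. For $V,W$ of opposite signs, let $\omega_{V,W}=\omega_{W,V}$ be the Weil representation of $G(V)\times G(W)$. Orthogonal groups act linearly in the Schrödinger model.

When $E\ne F$, each space is understood to carry a splitting character as in [Ku94]. These characters multiply under direct sums, are inverted under $V\mapsto-V$, and are trivial for $\mathbb H$. With these conventions, $\omega_{V,W}$ takes direct sums in either variable to tensor products, and $\omega_{-V,W}=\overline{\omega_{V,W}}$.

**The mixed model.** Write $V^+=V\oplus\mathbb H=Ef\oplus V\oplus Ef^*$. The stabilizer of $f$ in $G(V^+)$ is $Q(V)=G(V)\ltimes N(V)$. The group $N(V)$ is an extension of $V$ by a central subgroup $Z(V)$, which is trivial if $V$ is orthogonal and is isomorphic to $F$ otherwise.

For $y\in W$, the map $v\mapsto v\otimes y$ lifts to a homomorphism from $N(V)$ to the Heisenberg group of $V\otimes W$. It extends $\omega_{V,W}$ to a representation $\omega^y_{V,W}$ of $Q(V)$, which commutes with the stabilizer of $y$ in $G(W)$. The group $Z(V)$ acts by the character corresponding to $\langle y,y\rangle$.

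We have $\omega_{V^+,W}=L^2(W,\omega_{V,W})$, and its smooth vectors are the Schwartz functions $W\to\omega^\infty_{V,W}$. For $q\in Q(V)$, $h\in G(W)$ and $t\in\mathrm{GL}(Ef)$,
$$\begin{aligned}(q\phi)(y)&=\omega^y_{V,W}(q)\phi(y),\\ (h\phi)(y)&=\omega_{V,W}(h)\phi(h^{-1}y),\\ (t\phi)(y)&=\gamma(t)|t|^{\dim W/2}\phi(\bar t y),\qquad |\gamma(t)|=1.\end{aligned} \tag{2.5}$$

Exchanging the roles of the spaces gives $\omega_{V,W^+}=L^2(V,\omega_{V,W})$. Let $N(V)$ act on this space through the new isotropic vector of $W^+$. It then multiplies the value at $x\in V$ by a character of $N(V)/Z(V)=V$, which we call $\psi_x$. The map $x\mapsto\psi_x$ identifies $V$ with its dual.

**Decay.** For $a\in A^+(W)$, $b\in A^+(V)$ and $t>0$, put
$$p=p(t)=\#\{i:\log|a_i|>t\},\qquad q=q(t)=\#\{i:\log|b_i|>t\}.$$
In a suitable Schrödinger model, $(b,a)$ acts by a dilation. Its matrix coefficients are therefore bounded by $\prod|\lambda|^{-1/2}$, where $\lambda$ runs over its eigenvalues on $V\otimes W$ with $|\lambda|>1$. Each pair $(a_i,b_l)$ contributes $\max(|a_i|,|b_l|)^{-1}$ to this product. Including the anisotropic kernels, we obtain
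$$|\langle\omega_{V,W}(b,a)\phi,\phi'\rangle|\le\|\phi\|_*\|\phi'\|_*\exp\Big(-\int_0^\infty\big(\tfrac p2\dim V+\tfrac q2\dim W-pq\big)\,dt\Big). \tag{2.6}$$
Here and below, $\|\cdot\|_*$ denotes a suitable continuous seminorm on smooth vectors. In particular,
$$|\langle\omega_{V,W}(h)\phi,\phi'\rangle|\le\|\phi\|_*\|\phi'\|_*\,\Phi_W(h)^{\dim V}\qquad(h\in G(W)). \tag{2.7}$$

### 2.3. The Bessel and Fourier–Jacobi subgroups

Fix a basis vector $e$ of $L$. We define subgroups $R_c\subset G(V_c)$ and unitary representations $\nu_c$ of $R_c$. The first three are
$$(R_0,\nu_0)=(G(V),\omega_{V,L}),\qquad (R_1,\nu_1)=(G(V),1),\qquad (R_2,\nu_2)=(Q(V),\omega^e_{V,L}).$$
Put $x_1=e$. For $c\ge2$, let $x_c$ be the new isotropic vector $f$ of $V_c=V_{c-2}^+$. For $c\ge3$, set
$$R_c=R_{c-2}\ltimes N(V_{c-2}),\qquad \nu_c=\nu_{c-2}\otimes\psi_{x_{c-2}}.$$
This makes sense because $R_{c-2}$ fixes $x_{c-2}$.

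The group $R_c$ is unimodular. It has the form $G(V)\ltimes U_c$, where $U_c$ is the unipotent radical of the stabilizer of an isotropic flag. For $c\ge0$ we define
$$I_c(\tau)=\operatorname{Ind}_{R_c}^{G(V_c)}(\tau\otimes\nu_c).$$
Every $I_c$ commutes with twisting by standard characters.

Write $\rho=\tau\otimes\nu_c$. For $\alpha\in C_c^\infty(G(V_c))$ and $\xi\in\tau^\infty\otimes\nu_c^\infty$, put
$$s_{\alpha,\xi}(g)=\int_{R_c}\alpha(rg)\rho(r)^{-1}\xi\,dr.$$
These sections span a dense subspace of $I_c(\tau)$, stable under the projectors onto $K$-types. Unfolding gives
$$\langle g\cdot s_{\alpha,\xi},s_{\alpha',\xi'}\rangle=\int_{G(V_c)}\int_{R_c}\alpha(rxg)\overline{\alpha'(x)}\,\langle\rho(r)^{-1}\xi,\xi'\rangle\,dr\,dx. \tag{2.8}$$

### 2.4. $k$-tempered representations

Let $k\ge0$. A unitary representation $\tau$ of $G$ is *$k$-tempered* if, for all $v,v'$ in some dense subspace and all $\varepsilon>0$,
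$$|\langle\tau(g)v,v'\rangle|\ll\Xi(g)\Phi(g)^{-k-\varepsilon}.$$
By [CHH], $0$-tempered means tempered.

For a $K$-type $\mu$, let $e_\mu$ be the projector onto it, and put $\mathsf S(v)=\sum_\mu(\dim\mu)^2\|e_\mu v\|$. This is finite on smooth vectors.

**Lemma 2.1.** *If $\tau$ is $k$-tempered, then*
$$|\langle\tau(g)v,v'\rangle|\le C\,\mathsf S(v)\mathsf S(v')\,\Xi(g)\Phi(g)^{-k},$$
*where $C$ depends only on $G$ and $k$. A direct integral is $k$-tempered if and only if almost all of its fibres are.*

*Proof.* We follow the spectral radius argument of [CHH]. The function $w=\Xi\Phi^{-k-\varepsilon}$ satisfies $\int_Kw(g\kappa g')\,d\kappa\le w(g)w(g')$. Put $D=(\dim\mu\dim\mu')^2$. The measure $\lambda=e_{\mu'}*\delta_g*e_\mu$ is bounded in absolute value by $D$ times the invariant probability measure on $KgK$. Hence, for $v$ in the given dense subspace,
$$\big\langle\tau\big((\lambda^**\lambda)^{*n}\big)v,v\big\rangle\ll_v\big(D^2w(g)w(g^{-1})\big)^n .$$
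By the spectral theorem, $\|\tau(\lambda)\|^2\le D^2w(g)w(g^{-1})$. Let $\varepsilon\to0$ and sum over $K$-types to get the first claim. The second follows by applying this operator bound to a countable dense set of $g$. ∎

**Lemma 2.2.** *If $\tau$ is $k$-tempered and $c\ge0$, then $I_c(\tau)$ is $k$-tempered.*

*Proof.* In (2.8), write $r=nh$ with $n\in U_c$ and $h\in G(V)$. Then
$$|\langle\rho(r)^{-1}\xi,\xi'\rangle|\ll\Xi_V(h)\Phi_V(h)^{-k}.$$
On the support of the integrand, $r$ differs from $g^{-1}$ by bounded factors on both sides. So $\Phi_V(h)^{-1}\ll\Phi(g)^{-1}$ by (2.4), and we may take out the factor $\Phi(g)^{-k}$.

Now dominate $|\alpha|$ and $|\alpha'|$ by right $K$-invariant test functions. By (2.8) again, what remains is a $K$-fixed matrix coefficient of $\operatorname{Ind}_{R_c}^{G(V_c)}\tau_0$. Here $\tau_0$ is the principal series of $G(V)$ with spherical function $\Xi_V$, on which $U_c$ acts trivially. This induced representation is tempered, since $\tau_0$ is tempered and $U_c$ is amenable. The coefficient is therefore $\ll\Xi(g)$. ∎

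## 3. The unitary theta lift

Let $d=d(W,V)\ge0$, and let $\tau$ be a $d$-tempered representation of $G(W)$. On $\omega^\infty_{V,W}\otimes\overline{\tau^\infty}$ define the Hermitian form
$$B(\phi\otimes\bar v,\phi'\otimes\bar v')=\int_{G(W)}\langle\omega_{V,W}(h)\phi,\phi'\rangle\,\overline{\langle\tau(h)v,v'\rangle}\,dh. \tag{3.1}$$
By (2.2), (2.7) and Lemma 2.1, the integrand is bounded by a constant times
$$\|\phi\|_*\|\phi'\|_*\mathsf S(v)\mathsf S(v')\,\Xi(h)^2\Phi(h).$$
So the integral converges absolutely and is continuous in all four vectors.

When $B$ is non-negative, we let $\Theta_V(\tau)$ be the associated Hilbert space. It is a unitary representation of $G(V)$. By continuity, it is unchanged if $\tau^\infty$ is replaced by any dense subspace on which $\mathsf S$ is finite and which is stable under the $e_\mu$.

**Proposition 3.1.** *Put $k=\max(d-1,0)$, and let $\tau$ be $k$-tempered.*

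1. *The form $B$ is non-negative.*
2. *$\Theta_V(\tau)$ is $k$-tempered.*
3. *If $\tau$ is irreducible, then $\Theta_V(\tau)$ is zero or the unitary completion of the irreducible theta lift $\theta_V(\tau)$.*
4. *If $\tau=\int^\oplus\tau_x\,dx$, then $\Theta_V(\tau)=\int^\oplus\Theta_V(\tau_x)\,dx$.*

*Proof.* (1) If $\tau$ is a multiple of the regular representation, then $B$ is a sum of squared norms in $\omega_{V,W}$. Suppose next that $\tau$ is tempered. The matrix of coefficients of finitely many $K$-finite vectors is a locally uniform limit of such matrices for multiples of the regular representation, with the same $K$-types and bounded norms. Dominated convergence gives $B\ge0$. This is the argument of [HLS, Theorem A.5].

In general we may assume that $d\ge1$ and that $G(W)$ is non-compact, so that $\dim V>d$. Write $V=V'\oplus V''$ with $\dim V''\in\{d-1,d\}$, choosing the even value if $V$ is symplectic. By (2.7), $\tau\otimes\overline{\omega_{V'',W}}$ is tempered. On a dense subspace, $B$ is the form attached to this representation and to $V'$. Since $d(W,V')\ge0$, the tempered case applies.

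(2) Let $b\in A^+(V)$. We bound a matrix coefficient of $\Theta_V(\tau)$ at $b$ using (2.1), (2.6) and Lemma 2.1, and we multiply by $\delta^{1/2}(b)\Phi(b)^k$. The result is at most a constant times
$$\int_{A^+(W)}(1+\log|a_1|)^N\exp\Big(\int_0^\infty\mathcal E(p,q)\,dt\Big)\,da,$$
where
$$\begin{aligned}2\mathcal E(p,q)={}&p\,m(W)-p(p-1)+pk\\&+q\,m(V)-q(q-1)-qk\\&-p\dim V-q\dim W+2pq .\end{aligned}$$
Substituting $\dim V=m(W)+1+d$ and $\dim W=m(V)+1-d$ gives
$$2\mathcal E(p,q)=-(p-q)(p-q+d-k).$$
This is non-positive, because $p-q$ is an integer and $d-k\in\{0,1\}$. For $t>\log|b_1|$ we have $q=0$, so $\mathcal E\le-p/2$. The integral is therefore bounded by a power of $1+\log|b_1|$, which proves (2).

(3) The smooth (or $K$-finite) part of the image of $\omega^\infty_{V,W}\otimes\overline{\tau^\infty}$ is a quotient of the big theta lift. It has finite length and is unitary, so it is semisimple. Howe duality [Ho, GT] shows that it is zero or $\theta_V(\tau)$.

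(4) By Fubini's theorem and Lemma 2.1, $\Theta_V(\tau)$ embeds isometrically in the right side. The image is stable under bounded measurable functions of $x$. It contains a countable set that is total in almost every fibre. Hence it is the whole space. ∎

**Remark 3.2.** If $F$ is non-archimedean or $\mathbb C$, then in (3) we have $\Theta_V(\tau)\ne0$ exactly when $\theta_V(\tau)\neq0$. This is the non-vanishing theorem for local doubling integrals [GQT, §11], [Ya]. Over these fields, the Langlands data of theta lifts are computed in [AB] and [AG, BH]. Over $\mathbb R$, non-vanishing in Theorem 1.2 refers to the form (3.1).

## 4. Theta lifts and the functors $I_c$

In this section $d=d(W,V)\ge1$ and $\tau$ is $(d-1)$-tempered. We write $R_c,\nu_c,x_c$ for the objects of §2.3 attached to $V$, and $R'_c,\nu'_c,y_c$ for those attached to $W$. Equalities of integrals hold up to positive constants that depend only on Haar measures.

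### 4.1. Reduction to an integral over $R'_{c+1}$

Let $c\ge0$, $\omega=\omega_{V_c,W_{c+1}}$ and $\rho=\tau\otimes\nu'_{c+1}$. For $\phi,\phi'\in\omega^\infty$ and $\xi,\xi'\in\tau^\infty\otimes\nu'^{\,\infty}_{c+1}$, put
$$B_c(\phi\otimes\bar\xi,\phi'\otimes\bar\xi')=\int_{R'_{c+1}}\langle\omega(r)\phi,\phi'\rangle\,\overline{\langle\rho(r)\xi,\xi'\rangle}\,dr .$$

**Lemma 4.1.** *The integral of the absolute value of this integrand is $\ll_{\xi,\xi'}\|\phi\|_*\|\phi'\|_*$.*

*Proof.* Write $r=nh$, with $n$ unipotent and $h\in G(W)$. We have $\dim V_c=m(W_{c+1})+d$. By (2.2), (2.4) and (2.7),
$$|\langle\omega(nh)\phi,\phi'\rangle|\ll\|\phi\|_*\|\phi'\|_*\,\Xi(nh)\,\Phi(nh)^{1/2}\,\Phi_W(h)^{d-1/2}.$$
The other factor is $\ll\Xi_W(h)\Phi_W(h)^{1-d}$. Integrate over $n$ using (2.4), together with (2.3) when $c+1$ is odd. What remains is $\int_{G(W)}\Xi_W^2\Phi_W^{1/2}$, which is finite. ∎

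By Lemma 2.2, $I_{c+1}(\tau)$ is $(d-1)$-tempered. Since $d(W_{c+1},V_c)=d-1$, the form $B$ of (3.1) is defined for $I_{c+1}(\tau)$ and $V_c$.

**Lemma 4.2.** *If $B_c$ is non-negative, then so is this form $B$, and $\Theta_{V_c}(I_{c+1}(\tau))$ is isomorphic to the Hilbert space $\mathcal H_c$ associated with $B_c$.*

*Proof.* Insert (2.8) in (3.1) and take $rxg$ as a new variable in place of $g$. Lemma 4.1 justifies the change of order, and we obtain
$$B\big(\phi\otimes\overline{s_{\alpha,\xi}},\,\phi'\otimes\overline{s_{\alpha',\xi'}}\big)=B_c\big(\omega(\bar\alpha)\phi\otimes\bar\xi,\ \omega(\bar\alpha')\phi'\otimes\bar\xi'\big).$$
By continuity of the two forms, the vectors on either side span dense subspaces. The identity commutes with the action of $G(V_c)$. ∎

### 4.2. Computation of $\mathcal H_c$

The group $R'_{c+1}$ fixes $y_{c+1}$. So the action of $Q(V_c)$ through $\omega^{y_{c+1}}$ preserves $B_c$. The induction below needs this larger group.

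**Proposition 4.3.** *For every $c\ge0$, the form $B_c$ is non-negative, and*
$$\mathcal H_c\cong\operatorname{Ind}_{R_{c+2}}^{Q(V_c)}\big(\Theta_V(\tau)\otimes\nu_{c+2}\big)$$
*as representations of $Q(V_c)$. In particular, $\mathcal H_c\cong I_c(\Theta_V(\tau))$ as representations of $G(V_c)$.*

*Proof.* The last assertion follows from the first because $R_{c+2}=R_c\ltimes N(V_c)$.

**The case $c=0$.** Here $R'_1=G(W)$ and $\omega^e_{V,W\oplus L}=\omega_{V,W}\otimes\omega^e_{V,L}$. Hence $\mathcal H_0=\Theta_V(\tau)\otimes\nu_2$.

**The case $c=1$.** Here $R'_2=Q(W)$ and $\nu'_2=\omega^e_{W,L}$. Realize $\omega$ on $L^2(V_1,\omega_{V_1,W})$. For $\zeta\in\omega^\infty_{W,L}$, let $T(\phi,\zeta)\in\omega^\infty_{V,W}$ be the partial inner product of $\phi(e)\in\omega_{V,W}\otimes\omega_{L,W}$ with $\zeta$. We claim that
$$\int_{N(W)}\langle\omega(n)\phi,\phi'\rangle\overline{\langle\nu'_2(n)\zeta,\zeta'\rangle}\,dn=\int_{G(V)\backslash G(V_1)}\langle T(g\phi,\zeta),T(g\phi',\zeta')\rangle\,dg. \tag{4.1}$$

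Write the first factor on the left as an integral over $x\in V_1$. Fourier inversion on $Z(W)$ restricts $x$ to the smooth quadric $\langle x,x\rangle=\langle e,e\rangle$. By Witt's theorem, this quadric is $G(V)\backslash G(V_1)$ via $x=g^{-1}e$.

The second factor is rapidly decreasing on $N(W)/Z(W)$, so the two remaining integrals can be interchanged. After translating $x$ to $e$, the group $N(W)$ acts only on the factor $\omega_{L,W}$. Schur orthogonality for the Heisenberg group now gives (4.1).

Replace $(\phi,\zeta)$ by $(h\phi,h\zeta)$, and integrate over $h\in G(W)$ against $\overline{\langle\tau(h)v,v'\rangle}$. Choose representatives $g$ of polynomial size in $x$. Then $\|T(g\phi,\zeta)\|_*$ decreases rapidly in $x$, and the bound following (3.1) allows us to interchange the integrals. Thus
$$\phi\otimes\overline{v\otimes\zeta}\longmapsto\big(g\mapsto T(g\phi,\zeta)\otimes\bar v\big)$$
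is an isometry from $B_1$ into $\operatorname{Ind}_{G(V)}^{G(V_1)}\Theta_V(\tau)$. In particular, $B_1\ge0$.

The image is stable under multiplication by compactly supported smooth functions of $x$, and its values are dense in each fibre. It is therefore dense. Finally, $N(V_1)$ acts at $x$ by $\psi_x$, and $\psi_e=\nu_3$. This proves the case $c=1$.

**The case $c\ge2$.** Put $V_-=V_{c-2}$, $W_-=W_{c-1}$ and $y=y_{c-1}$. Then
$$R'_{c+1}=R'_{c-1}\ltimes N(W_-),\qquad \nu'_{c+1}=\nu'_{c-1}\otimes\psi_y .$$
Use the mixed model twice. A vector $\phi$ is a Schwartz function on $V_c$, and its value $\phi(x_c)$ is a Schwartz function on $W_-$. Define
$$T\phi=\phi(x_c)(y)\in\omega^\infty_{V_-,W_-}.$$
By (2.5), the map $T$ is surjective and $R'_{c-1}$-equivariant. It is also $Q(V_-)$-equivariant when $Q(V_-)$ acts on the target through $\omega^y$. We claim that
$$\int_{N(W_-)}\langle\omega(n)\phi,\phi'\rangle\,\overline{\psi_y(n)}\,dn=\int_{Q(V_-)\backslash G(V_c)}\langle T(g\phi),T(g\phi')\rangle\,dg. \tag{4.2}$$

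Again write the inner product on the left as an integral over $x\in V_c$. Fourier inversion on $Z(W_-)$ restricts $x$ to the cone of non-zero isotropic vectors, which is $Q(V_-)\backslash G(V_c)$. If $V_c$ is symplectic, there is nothing to do at this step. Otherwise $\dim_FV_c\ge5$, so the push-forward of a Schwartz function under $x\mapsto\langle x,x\rangle$ is continuous at $0$, as the inversion requires.

For isotropic $x$, the integrand is a Schwartz function of $x\otimes w$, where $w\in W_-=N(W_-)/Z(W_-)$. The integral of its absolute value over $w$ decreases rapidly for large $x$. For small $x$ it is $O(\|x\|^{-\dim W_-})$, where the norm scales by $|\cdot|$. The invariant measure on the cone is homogeneous of degree
$$m(V_c)=\dim W_-+d>\dim W_- .$$
So the integrals over $x$ and $w$ can be interchanged. Translate $x$ to $x_c$. Then $N(W_-)$ acts on $(g\phi)(x_c)$ by multiplying its value at $y'$ by $\psi_{y'}$. Fourier inversion on $W_-$ selects $y'=y$ and proves (4.2).

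Every coset in $Q(V_-)\backslash G(V_c)$ has a representative $t\kappa$, with $t\in\mathrm{GL}(Ex_c)$ and $\kappa\in K$. By (2.5), up to a scalar of absolute value one,
$$T(t\kappa\phi)=|t|^{\dim W_-/2}\,(\kappa\phi)(t^{-1}x_c)(\bar t y).$$
Every continuous seminorm of this vector decreases rapidly as $|t|\to0$ or $\infty$. Lemma 4.1 for $c-2$ therefore allows us to integrate (4.2) over $R'_{c-1}$ and interchange the integrals. We obtain
$$B_c(\phi\otimes\bar\xi,\phi'\otimes\bar\xi')=\int_{Q(V_-)\backslash G(V_c)}B_{c-2}\big(T(g\phi)\otimes\bar\xi,\ T(g\phi')\otimes\bar\xi'\big)\,dg.$$

By induction, $B_c\ge0$. The density argument of the case $c=1$ applies again, and it gives
$$\mathcal H_c\cong\operatorname{Ind}_{Q(V_-)}^{G(V_c)}\mathcal H_{c-2}\cong\operatorname{Ind}_{R_c}^{G(V_c)}\big(\Theta_V(\tau)\otimes\nu_c\big).$$
The group $N(V_c)$ acts at $x=g^{-1}x_c$ by $\psi_x$. This is its action on the representation induced from $\nu_{c+2}=\nu_c\otimes\psi_{x_c}$, which completes the induction. ∎

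### 4.3. Proof of Theorem 1.1

For $c\ge0$, combine Lemma 4.2 and Proposition 4.3.

For $c=-1$, the decomposition $V=V_{-1}\oplus(-L)$ gives
$$\omega_{V,W}\otimes\bar\tau=\omega_{V_{-1},W}\otimes\overline{\tau\otimes\omega_{W,L}} .$$
The forms defining $\Theta_V(\tau)$ and $\Theta_{V_{-1}}(I_0(\tau))$ agree on pure tensors. These span a dense subspace of both, so the two are isomorphic as representations of $G(V_{-1})$. ∎

## 5. Parabolic induction and the tempered case

### 5.1. Parabolic induction

We recall the theory of adduced representations [Be, Sah, Bar]. Let $u$ be an irreducible unitary representation of $\mathrm{GL}_n(E)$, $n\ge1$. Its restriction to the mirabolic subgroup $P_n$ is irreducible, of the form
$$u|_{P_n}=\operatorname{Ind}_{\mathrm{GL}_{n-j}\cdot N_j}^{P_n}(u^-\otimes\psi_j). \tag{5.1}$$
Here $N_j$ consists of the upper unipotent matrices whose off-diagonal entries lie in the last $j$ columns. The character $\psi_j$ is non-trivial exactly on the last $j-1$ simple root groups. The integer $j$ is the *depth* of $u$. For $n=0$ we put $j=0$.

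Under parabolic induction, depths add and $(u_1\times u_2)^-=u_1^-\times u_2^-$. A tempered representation of $\mathrm{GL}_n$ has depth $n$. A character $\eta\circ\det_n$ has depth $1$, and its adduced representation is $\eta\circ\det_{n-1}$.

For genuine representations of a metaplectic group, $u\rtimes\tau$ includes the usual twist by the Weil factor. In the mixed model of $\omega_{V,L}$, the general linear factor of a Levi subgroup acts by dilations times a unitary character of the determinant. For even $c$, the representation $u^\flat$ is $u^-$ twisted by this character, with Weil factors absorbed into $\rtimes$.

**Proposition 5.1.** *For any unitary representation $\tau$ of $G(V)$,*
$$I_c(u\rtimes\tau)\cong u^\flat\rtimes I_{c+2j}(\tau).$$

*Proof.* We may assume $n\ge1$. The representation $u\rtimes\tau$ is induced from the stabilizer $P$ of an isotropic subspace $X$ of dimension $n$.

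Let $c=-1$. Write
$$V\oplus\mathbb H^n=V_{2n-1}\oplus(-L),\qquad V_{2n-1}=X'\oplus V\oplus L\oplus X'^*,$$
and let $e'\in-L$ correspond to $e$. By Witt's theorem, the isotropic $n$-planes not contained in $V_{2n-1}$ form a single $G(V_{2n-1})$-orbit. This orbit has full measure, and $X=X'+E(e+e')$ represents it.

The stabilizer of $X$ is $(\mathrm{GL}(X')\times G(V))\ltimes N_{X'}$, where $N_{X'}$ is the unipotent radical of the stabilizer of $X'$. It acts on $X$ through $P_n$ and on $X^\perp/X$ through $G(V)$. The inverse image of $\mathrm{GL}_{n-j}\cdot N_j$ in it is
$$(\mathrm{GL}_{n-j}\times R_{2j-1})\ltimes N_{X''},\qquad X''\subset X',\quad\dim X''=n-j.$$
The character $\psi_j$ is trivial on $N_{X''}$, and it gives $\nu_{2j-1}$ up to conjugation by the split torus. Mackey's theorem, (5.1) and induction in stages prove the claim.

Let $c=0$. We have
$$I_0(u\rtimes\tau)=\operatorname{Ind}_P\big(u\otimes\tau\otimes\omega_{V\oplus\mathbb H^n,L}\big),\qquad \omega_{V\oplus\mathbb H^n,L}=L^2(X^*,\omega_{V,L}).$$
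The group $P$ is transitive on $X^*\smallsetminus\{0\}$, with stabilizer $(P_n\times G(V))\ltimes N_X$. This stabilizer acts on the fibre through its quotient $\mathrm{GL}_{n-1}\times Q(V)$, by the character above tensored with $\omega^e_{V,L}$. Insert (5.1). The inverse image of $\mathrm{GL}_{n-j}\cdot N_j$ is now $(\mathrm{GL}_{n-j}\times R_{2j})\ltimes N_{X''}$, and we conclude as before.

In general, write $c=c'+2i$ with $c'\in\{-1,0\}$. Let $u_0$ be an irreducible tempered representation of $\mathrm{GL}_i(E)$. The two cases already proved give
$$I_c(u\rtimes\tau)\cong I_{c'}\big((u_0\times u)\rtimes\tau\big)\cong u^\flat\rtimes I_{c'+2(i+j)}(\tau).\qquad∎$$

### 5.2. The tempered case

The next statement is essentially known; compare [SV, §6]. We include the reduction in order to define $\Sigma_c$.

Let $\pi_0$ be irreducible and tempered. Write $c=c'+2i$ as above. Choose a unitary principal series $u_0$ in general position, so that $\pi'=u_0\rtimes\pi_0$ is irreducible. Put $\mathcal D=\pi'^{\,\infty}$ if $c'=-1$, and $\mathcal D=\pi'^{\,\infty}\otimes\omega^\infty_{V_c,L}$ if $c'=0$.

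Let $\Sigma_c(\pi_0)$ be the set of irreducible tempered representations $\sigma$ of $G(V_c)$ for which the local period
$$\int_{G(V_c)}\langle g\xi,\xi'\rangle\,\overline{\langle\sigma(g)v,v'\rangle}\,dg\qquad(\xi,\xi'\in\mathcal D,\ v,v'\in\sigma^\infty) \tag{5.2}$$
is not identically zero.

**Proposition 5.2.** *We have $I_c(\pi_0)\cong\int^\oplus_{\Sigma_c(\pi_0)}\sigma\,d\sigma$. In particular, $\Sigma_c(\pi_0)$ is independent of $u_0$ up to a null set.*

*Proof.* By Proposition 5.1, $I_c(\pi_0)\cong I_{c'}(\pi')$. By (2.3) and (2.7), the matrix coefficients of $\mathcal D$ lie in the Harish-Chandra Schwartz space of $G(V_c)$. The Plancherel formula therefore decomposes $I_{c'}(\pi')$ against $d\sigma$. The multiplicity space at $\sigma$ is the completion of $\mathcal D\otimes\overline{\sigma^\infty}$ for the form (5.2). It has dimension at most one by the multiplicity one theorems [AGRS, SZ, Su]. ∎

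For Bessel pairs of $p$-adic groups and of real unitary groups, (5.2) is non-zero exactly when the pair is distinguished [Wa, BP]. The set $\Sigma_c(\pi_0)$ is then described by the root numbers of the tempered GGP conjecture.

If $V=0$, or if $V$ is an orthogonal line, then $I_c(\pi_0)$ is a Gelfand–Graev representation. In that case the Whittaker–Plancherel theorem identifies $\Sigma_c(\pi_0)$, up to a null set, with the tempered representations that are generic for the corresponding Whittaker datum.

## 6. Application to the non-tempered GGP problem

### 6.1. Proof of Theorem 1.2

Since the $d_i$ are non-decreasing, Proposition 3.1(2) shows by induction that $\pi_i$ is defined and $(d_i-1)$-tempered. Likewise $\sigma_i$ is defined and $\max(d_i-2,0)$-tempered, because
$$d\big(V^{i-1}_{c_{i-1}},V^i_{c_i}\big)=d_i-1.$$

We have $c_{i-1}=c_i+1$. Theorem 1.1 therefore gives
$$I_{c_i}(\pi_i)\cong\Theta_{V^i_{c_i}}\big(I_{c_{i-1}}(\pi_{i-1})\big)\otimes\chi_i .$$
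Start from Proposition 5.2 and apply Proposition 3.1(4) at each step. This yields
$$I_{c_k}(\pi_k)\cong\int^\oplus_{\Sigma_{c_0}(\pi_0)}\sigma_k\,d\sigma .$$
By Proposition 5.1, $I_c(\pi)\cong u^\flat\rtimes I_{c_k}(\pi_k)$. Induction commutes with direct integrals, so (1.2) follows. The last assertion follows from Proposition 3.1(3) and the injectivity in Howe duality. ∎

### 6.2. Proof of Corollary 1.3

We must write each representation in the form (1.1), with $V^0$ zero or an orthogonal line. This is a matter of quoting classification theorems. In every case, $d_k\ge\dots\ge d_1$ are the sizes of the blocks of good parity, removed in that order.

(1) By Mœglin–Renard [MR], a representation of Arthur type of a complex classical group is irreducibly induced from unitary characters of general linear factors and a special unipotent representation of good parity. The latter is an iterated theta lift, with twists by sign characters, in which the largest block is added last [Mœ17, Ba]. By Remark 3.2, these lifts are the lifts $\Theta$.

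(2) By [BMSZ1], a special unipotent representation is irreducibly induced from a unitary representation of a general linear group and a special unipotent representation of good parity. By [BMSZ2], all those of good parity are iterated theta lifts with twists by quadratic characters, and each lift is realized by the integral (3.1). The convention there differs from ours by complex conjugation, which preserves the class (1.1).

(3) By [Mœ06], the blocks that are not of good parity split off by irreducible induction from unitary characters. In the remaining parameter, every block is $\eta\boxtimes S_d$ with $\eta$ an unramified quadratic character. The unramified theta correspondence takes spherical representations to spherical representations and, up to a twist, adds such a block to the Satake parameter [Ku86]. The character $\eta$ is accounted for by the discriminant of the orthogonal space, by a standard character, or by the splitting character. Remove a largest block and argue by induction, using Remark 3.2. ∎

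### 6.3. Examples and consequences

**Special periods.** Let $V$ be orthogonal of dimension at least $2$. The trivial representation of $\mathrm O(V)$ is the lift from the zero symplectic space. Theorem 1.2 gives
$$L^2\big(R_{2r+1}\backslash \mathrm O(V_{2r+1}),\nu_{2r+1}\big)\cong\int^\oplus\Theta_{V_{2r+1}}(\sigma)\,d\sigma,$$
where $\sigma$ runs over the generic tempered representations of $\mathrm{Sp}_{2r+2}$ or $\mathrm{Mp}_{2r+2}$. This is the local spectral counterpart of the relation between special Bessel periods and generic lifts in [HK, Theorem 4.1]. For $r=0$ it is the decomposition of a quadric found in [GG].

**The minimal representation.** Let $\dim V\ge8$ be even, and lift the trivial representation of $\mathrm{SL}_2$ to $\mathrm O(V)$. This is a tower with $k=2$, $V^0=0$ and $(d_1,d_2)=(3,\dim V-3)$. For $c=-1$ we have $c_0=1$, and $\Sigma_1$ consists of the two characters of $\mathrm O(1)$. The restriction is therefore the sum of the lifts of the even and odd Weil representations of $\mathrm{Mp}_2$, in agreement with [KØ].

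**Higher codimension.** The integrand of (1.2) again has the form (1.1), once the lifts with $d_i-1=0$ are absorbed into the tempered representation. Repeated use of Theorem 1.2 therefore decomposes the restriction of $\pi$ to the isometry group of any non-degenerate subspace of an orthogonal or Hermitian space. In the symplectic and unitary cases, it decomposes the tensor product of $\pi$ with any number of Weil representations.
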